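\documentclass[10pt]{article}
\usepackage{amsmath,amsthm,amssymb,fullpage,enumerate}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\indic}{\mathbf 1}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\A}{\mathcal A}

\title{Ballistic annihilation with continuous velocities:\\ Dynamic scaling and universality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study particles that start from a renewal process on the line, move at i.i.d.\ constant velocities, and annihilate in pairs. When the velocity density behaves like $|v|^{\mu}$ near $0$, physicists have predicted since 1993 that the system becomes self-similar, with exponents depending on $\mu$ only.

We prove this prediction when $\mu$ is close enough to $-1$. The density of particles is asymptotic to $Ct^{-\alpha}$ and their mean speed to $C't^{-\beta}$, where $\alpha+\beta=1$ and $\alpha$ differs from the value given by dimensional analysis. The rescaled configuration converges locally in total variation, at a polynomial rate, to a stationary Markov chain. This limit is universal and is not a Poisson process. For the corresponding bullet problem with a symmetric law, we locate the phase transition and show that the survival probability vanishes there as an exact power.
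\end{abstract}

\section{Introduction}

Ballistic annihilation models a chemical reaction whose reactants travel in straight lines. Its long-time behavior is well understood for a few discrete velocity laws. With two velocities it reduces to a random walk \cite{EF,BF}. With three symmetric velocities, Haslegrave, Sidoravicius and Tournier \cite{HST} found the phase transition and the decay of the densities, and showed that both are insensitive to the law of the interdistances. The asymmetric case is studied in \cite{JL}.

The question asked by Ben-Naim, Redner and Leyvraz \cite{BRL} concerns \emph{continuous} velocities. Suppose that the velocity density behaves like $|v|^\mu$ near $0$, with $\mu>-1$. The dynamic scaling hypothesis says that the density of particles decays like $t^{-\alpha}$, that their speed decays like $t^{-\beta}$ with $\alpha+\beta=1$, and that the rescaled system has a limit depending only on $\mu$. This picture is supported by simulations and by the Boltzmann approximation \cite{BRL,RDP,KS,Tr}. Even in that approximation, $\alpha$ solves a nonlinear eigenvalue problem with no known explicit solution \cite{KS}.

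Rigorous results on continuous velocities are of another kind. Broutin and Marckert \cite{BM} computed the law of the number of survivors in finite systems. General properties of infinite systems, and of the related bullet problem, appear in \cite{ST,Dy,Me}. Convergence to a self-similar profile was proved in \cite{ABL} for a Boltzmann equation in which a small fraction of the collisions annihilate. For the particle system on the line, we know of no atomless law for which a scaling limit had been obtained.

Our main result (Theorem~\ref{thm:main}) proves the scaling hypothesis, for the particle system itself, when $\eps=\mu+1$ is small. The exponent is anomalous: homogeneity of the velocity density would suggest $\alpha=\eps/(1+\eps)$, whereas $\alpha\sim2\eps$ as $\eps\to0$. This agrees to first order with the estimate $2\eps/(1+2\eps)$ of \cite{BRL,KS}. Our second result (Theorem~\ref{thm:bullet}) gives the critical speed and the critical exponent of the bullet problem for the symmetric laws of this family. In particular the transition is continuous, a property characterized in \cite{Me} but left open there.

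The method is perturbative, and the admissible range of $\eps$ is not explicit. It does not reach uniform or Gaussian velocities ($\eps=1$), nor constant interdistances.

Three ideas are borrowed. The fact that a surviving particle separates the system into independent halves was used by Piasecki \cite{Pi} to close the evolution equations, and is central in \cite{HST}. Proving long-time asymptotics by iterating a renormalization map goes back to \cite{BKL}, among others. Finally, as $\eps\to0$ our map reduces to a process in which triples of neighboring intervals merge. Such processes are solvable by Laplace transform; see \cite{FRT}.

\section{Definitions, notations and results}

Let $\eps\in(0,1/40]$, and let $\rho(dv)=\frac\eps2|v|^{\eps-1}dv$ on $\R$, so that $\rho([-r,r])=r^\eps$. Particles start from a stationary renewal process whose interdistances have density $m$ and mean $1$. Their velocities are i.i.d.\ with law $a(v)\rho(dv)$, independent of the positions. We assume that $a$ vanishes outside $[-1,1]$ and that, for some $B\ge1$,
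\begin{equation}\label{eq:hyp}
m(x)\le Be^{-x/B}\quad(x>0),\qquad |a(v)-a(0)|\le B|v|^{1/10}\quad(|v|\le1).
\end{equation}
The \emph{reference model} has Poisson positions and $a=\indic_{[-1,1]}$. Each particle keeps its velocity until it meets another one, and both then disappear. Since speeds are bounded and have a density, the process is well defined and has no triple collision.

\subsection{Notation}

Let $c(t)$ be the density of particles alive at time $t$. Number these particles from left to right under the Palm measure, that is, as seen from a typical one. Let $V_i(t)$ be the velocity of the $i$th, and $Y_i(t)$ its distance at time $t$ to the previous one.

Given a renewal point at $0$, let $R_t(v)$ be the probability that the particles started in $(0,\infty)$, evolving alone, do not touch the line $s\mapsto vs$ up to time $t$. Define $L_t(v)$ in the same way with $(-\infty,0)$. Then $\theta(v)=\lim_{t\to\infty}R_t(v)$ is the survival probability of a leftmost particle of velocity $v$.

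We write $\jb v=\max(1,|v|)$ and $\eta=1/10$. Let $g(x)=(2\pi x)^{-1/2}e^{-x/2}$ be the density of the square of a standard Gaussian, and let $g_s(x)=g(x/s)/s$. The symbol $o(1)$ always refers to $\eps\to0$. It is uniform in $a$ subject to \eqref{eq:hyp}, in time, and in all variables not fixed beforehand.

\subsection{Results}

\begin{theorem}\label{thm:main}
For all small $\eps$ there are a number $\alpha=\alpha(\eps)\in(0,1)$ and a stationary Markov chain $(V_i,Y_i)_{i\in\mathbb Z}$, whose law depends only on $\eps$, with the following property. For all $m$ and $B$ there is $\eps_0>0$ such that, if $\eps<\eps_0$ and \eqref{eq:hyp} holds, then for some $C,\sigma>0$:
\begin{enumerate}[a)]
\item $c(t)=Ct^{-\alpha}(1+O(t^{-\sigma}))$ as $t\to\infty$.
\item For every $k$, the law of $\bigl(tc(t)V_i(t),\,c(t)Y_i(t)\bigr)_{0\le i\le k}$ is at total variation distance $O(t^{-\sigma})$ from that of $(V_i,Y_i)_{0\le i\le k}$. All moments of the rescaled velocity converge. In particular the mean speed is asymptotic to $C't^{-\beta}$, where $C'>0$ and $\beta=1-\alpha$.
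\end{enumerate}
Moreover, as $\eps\to0$, we have $\alpha(\eps)/\eps\to2$, and the law of $Y_0$ converges weakly to $g$.
\end{theorem}

\begin{theorem}\label{thm:bullet}
In the setting of Theorem~\ref{thm:main}, assume that $a$ is even. Then $\theta(v)=0$ if and only if $v\ge0$, and for some $C>0$,
\[\theta(v)\sim C|v|^{\nu}\quad\text{as }v\uparrow0,\qquad\text{where }\nu=\frac{\alpha-\eps\beta}{2\beta}.\]
\end{theorem}

Exchanging space and time \cite{ST} turns this into a statement on bullets fired with delays of density $m$ and speeds $1/(2+v)$. The critical speed is $1/2$, and a first bullet of speed $s\downarrow1/2$ survives with probability asymptotic to a constant times $(s-1/2)^\nu$.

\subsection{Structure of the proofs and organization of the paper}

Section~\ref{sec:exact} encodes the state at time $t$ in a kernel, which evolves by an exact power series. When $\eps$ is small, two speeds are typically of very different orders of magnitude, so that particles act one at a time. Section~\ref{sec:step} makes this quantitative: over a time ratio $e^{M/\eps}$, the evolution is a small analytic perturbation of an explicit map. Section~\ref{sec:limit} shows that this map contracts near $g$, except in the directions of mass and mean. In Section~\ref{sec:main}, an exact eigenvalue equation removes the first direction and the choice of the unit of length removes the second, which proves Theorem~\ref{thm:main}. Section~\ref{sec:bullet} proves Theorem~\ref{thm:bullet}.

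\section{Exact identities}\label{sec:exact}

\subsection{The kernel and its evolution}

Let $n\ge1$, let $x_1,\dots,x_n>0$ and $w_0,\dots,w_n\in\R$, and put $y_i=x_1+\dots+x_i$. Start $n-1$ \emph{inner} particles from $y_1,\dots,y_{n-1}$ with velocities $w_1,\dots,w_{n-1}$, and let them evolve alone. Set $\chi_{s,t}=1$ if they all annihilate at times in $(s,t]$ without touching the \emph{boundary lines} $r\mapsto w_0r$ and $r\mapsto y_n+w_nr$. Otherwise set $\chi_{s,t}=0$. Thus $\chi_{s,t}=1$ if $n=1$, and $\chi_{s,t}=0$ if $n$ is even. The boundary lines are allowed to meet each other.

A \emph{kernel} is a measurable function $W(v,u;x)$ on $\R^2\times(0,\infty)$. With $w_0=v$ and $w_n=u$, define
\[\Phi_{s,t}W(v,u;x)=\sum_{n\ge1}\int_{x_1+\dots+x_n=x}\int\chi_{s,t}\prod_{i=1}^nW(w_{i-1},w_i;x_i)\prod_{i=1}^{n-1}\rho(dw_i),\]
where the outer integral is that of a convolution. Let $W_0(v,u;x)=a(u)m(x)$ and $W_t=\Phi_{0,t}W_0$. Then
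\begin{equation}\label{eq:semigroup}
W_t=\Phi_{s,t}W_s\qquad(0<s<t).
\end{equation}
Indeed, split a configuration at the inner particles alive at time $s$. Each piece evolves as if alone and vanishes by time $s$ without touching the two lines around it. Deleting the pieces does not change the trajectories of the other particles. Conversely, any such pieces can be inserted between lines that do not meet before time $s$.

Given a unit of length $\ell$, put $\delta=\ell/t$ and
\[S_{t,\ell}(v,u;x)=\ell\delta^\eps\,W_t(\delta v,\delta u;\ell x),\qquad S(t)=S_{t,1/c(t)}.\]
For $M,b>0$, write $\tau=e^{M/\eps}$ and $d=b/\tau$. By \eqref{eq:semigroup} and the homogeneity of $\rho$,
\begin{equation}\label{eq:Psi}
S_{\tau t,b\ell}=\Psi_{M,b}S_{t,\ell},\qquad\text{where}\quad\Psi_{M,b}W(v,u;x)=bd^\eps\,\Phi_{1,\tau}W(dv,du;bx).
\end{equation}
The map $\Psi_{M,b}$ does not depend on $t$, $m$ or $a$.

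Fix $\kappa\in(0,1/8]$ with $\kappa<1/B$, small enough for Lemma~\ref{lem:attract} to hold for $m$ and for the exponential density. Let $h(x)=x^{-2/3}(1+x)^{-1}e^{-\kappa x}$. We work in the Banach space of complex kernels with norm
\[\|W\|=\sup\frac{|W(0,0;x)|}{h(x)}+\sup\frac{|W(v,u;x)-W(0,u;x)|}{|v|^\eta\jb u^\eta h(x)}+\sup\frac{|W(v,u;x)-W(v,0;x)|}{\jb v^\eta|u|^\eta h(x)}.\]
Note that $|W(v,u;x)|\le\|W\|\jb v^\eta\jb u^\eta h(x)$. We write $\gamma=W(0,0;\cdot)$, and regard functions of $x$ alone as kernels. By \eqref{eq:hyp}, $\|W_0\|$ is bounded uniformly in $\eps$, and $a(0)=1+o(1)$.

We shall use Cauchy's estimate in the following form: an analytic map that is $o(1)$ on a ball has Lipschitz constant $o(1)$ on the ball of half the radius.

We also need an estimate on $\varrho(dw)=\jb w^{9/20}\rho(dw)$. This measure has mass $1$ on $[-1,1]$, and mass $o(1)$ on $\{\eps<|w|\le1\}$. On $\{|w|>1\}$ its density is at most $\eps|w|^{-21/40}$, which is $o(1)$ in $L^2\cap L^\infty$. Hence, for fixed $\lambda>0$,
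\begin{equation}\label{eq:varrho}
\sup_v\int_{|w|>\eps}e^{-\lambda|v-w|}\varrho(dw)=o(1),\qquad\iint_{|w|>\eps}e^{-\lambda|v-w|}\varrho(dv)\varrho(dw)=o(1).
\end{equation}

\subsection{The Markov chain of survivors}

\begin{proposition}\label{prop:chain}
Fix $K<\infty$. For small $\eps$ there are analytic functionals $Z$ and $\Lambda$ on $\{\|W\|\le K\}$ with the following properties.
\begin{enumerate}[a)]
\item The functionals $Z(W)-\int\gamma$ and $\Lambda(W)-\int x\gamma$ are $o(1)$, and so are their Lipschitz constants.
\item If $W=S_{t,\ell}$ lies in this ball, then $Z(W)=1$ and $\Lambda(W)=1/(\ell c(t))$.
\item In that case, the rescaled Palm law of $k+1$ consecutive survivors is a Lipschitz function of $W$ in total variation. The rescaled velocity has an exponential moment bounded in terms of $K$ and $\kappa$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\kappa_0=\kappa/4$ and $\widetilde W(v,u;x)=e^{\kappa_0(v-u)}\indic_{\{x>v-u\}}W(v,u;x)$. Then
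\[|\widetilde W(v,u;x)|\le\|W\|\jb v^\eta\jb u^\eta e^{-\kappa_0|v-u|}e^{2\kappa_0x}h(x).\]
Consider $T=\int\widetilde W\,dx$ and $T'=\int x\widetilde W\,dx$ as integral operators on $L^2(\rho)$, with bilinear pairing $(\cdot,\cdot)$. Let $J=\indic_{[-1,1]}$ and write
\[T=\Bigl(\int\gamma\Bigr)J\otimes J+E,\qquad T'=\Bigl(\int x\gamma\Bigr)J\otimes J+E'.\]
Both $E$ and $E'$ have Hilbert--Schmidt norm $o(1)\|W\|$. On $[-\eps,\eps]^2$ this follows from $|W-\gamma|\le2\eps^\eta\|W\|h$, and outside this square it follows from \eqref{eq:varrho}. Define
\[\mathsf R=(1-E)^{-1}J,\quad\mathsf L=(1-E^{\top})^{-1}J,\quad Z=(J,\mathsf R)\int\gamma,\quad\Lambda=\frac{(\mathsf L,T'\mathsf R)}{(\mathsf L,\mathsf R)}.\]
Cauchy's estimate on the ball of radius $2K$ gives a).

A particle is alive at time $t$ if and only if neither of the two half-line systems beside it, evolving alone, touches its line. Thus $c(t)=\int aL_tR_t\,d\rho$. With positive probability no other free trajectory meets that of a given particle before time $t$. Hence $c(t)>0$, and by the ergodic theorem each half-line contains survivors. Decomposing according to the first survivor gives, for every $v$,
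\begin{equation}\label{eq:eigen}
R_t(v)=\iint\indic_{\{x>(v-u)t\}}W_t(v,u;x)R_t(u)\,dx\,\rho(du),
\end{equation}
and $aL_t$ satisfies the adjoint equation.

So, for $W=S_{t,\ell}$, the function $f(v)=e^{\kappa_0v}R_t(\delta v)$ satisfies $Tf=f$. It is nonzero, and it lies in $L^2(\rho)$ because $u$ ranges over a bounded set in \eqref{eq:eigen}. Therefore $f=(\int\gamma)(J,f)\,\mathsf R$, and pairing with $J$ gives $Z(W)=1$. Likewise $e^{-\kappa_0v}(aL_t)(\delta v)$ is a multiple of $\mathsf L$.

The same decomposition shows that, under the Palm measure, the rescaled velocities $v_0,\dots,v_k$ and rescaled \emph{initial} distances $x_1,\dots,x_k$ of consecutive survivors have density
\begin{equation}\label{eq:palm}
\frac{1}{(\mathsf L,\mathsf R)}\,\mathsf L(v_0)\prod_{i=1}^k\widetilde W(v_{i-1},v_i;x_i)\,\mathsf R(v_k)
\end{equation}
with respect to $\prod\rho(dv_i)\prod dx_i$. The rescaled distances at time $t$ are $x_i+v_i-v_{i-1}$. The mean of $x_1$ is $\Lambda(W)$, and it also equals $1/(\ell c(t))$. This proves b).

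The operator $\int|\widetilde W|\,dx$ has norm at most $C\|W\|$, so \eqref{eq:palm} is Lipschitz in $W$ with values in $L^1$. Finally, repeat the construction with $\kappa_0/2$ in place of $\kappa_0$. The new eigenfunctions are multiples of $e^{-\kappa_0v/2}\mathsf R$ and $e^{\kappa_0v/2}\mathsf L$. The multipliers are bounded above and below, as one sees by integrating these nonnegative functions over $[-1,1]$. Hence $\int e^{\pm\kappa_0v/2}\mathsf L\mathsf R\,d\rho$ is bounded.
\end{proof}

\section{One step of renormalization}\label{sec:step}

For $M\ge0$ let $N=e^{2M}$, and define
\[G_M(z)=\frac{z}{\sqrt{N-(N-1)z^2}}=\sum_{n\ge1}c_nz^n,\qquad\Gamma_{M,b}\gamma(x)=b\sum_{n\ge1}c_n\gamma^{*n}(bx).\]
Since $G_M(z)^{-2}-1=N(z^{-2}-1)$, we have $G_M\circ G_{M'}=G_{M+M'}$. Since $g$ has Laplace transform $(1+2\lambda)^{-1/2}$, we have $\Gamma_{M,b}g_s=g_{sN/b}$.

\begin{proposition}\label{prop:step}
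For every $K$ there is $M_0\in(0,1/5]$ such that the following holds, uniformly in $M\in[M_0/2,M_0]$ and $b\in[e^M,e^{3M}]$. For small $\eps$, the maps $W\mapsto\Psi_{M,b}W$ and $W\mapsto\Gamma_{M,b}\gamma$ are analytic and uniformly bounded on $\{\|W\|\le K\}$, and
\[\sup_{\|W\|\le K}\|\Psi_{M,b}W-\Gamma_{M,b}\gamma\|=o(1).\]
If $\|W_0\|\le K$, then also $\|S_{\tau,b}-\Gamma_{M,b}m\|=o(1)$.
\end{proposition}

We first identify the coefficients $c_n$. Place $n-1$ particles in a row between two walls, with i.i.d.\ velocities of law $\rho$ restricted to $[-1,1]$. The numbers $|w_i|^\eps$ are then uniform on $[0,1]$. The particles with $|w_i|^\eps>q$ act in decreasing order of speed. Each one, if still present, is removed together with its nearest remaining neighbor in its direction. We say that this \emph{sequential rule} succeeds if all particles are removed and none aims at a wall.

\begin{lemma}\label{lem:seq}
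Let $p_n(q)$ be the probability of success, with $p_1=1$. Then $c_n=e^{-M}p_n(e^{-M})$.
\end{lemma}

\begin{proof}
Let $y(q)=\sum p_n(q)z^n$. Suppose that the last particle to act has $|w|^\eps=r$. Its victim is slower, which has probability $r$. It lies on either side, each with probability $1/2$. These two particles cut the row into three parts, in each of which the rule succeeds with threshold $r$. Hence $y(q)=z+\int_q^1r\,y(r)^3dr$, so $y(q)^{-2}=z^{-2}-1+q^2$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:step}]
Let $\Psi_n$ and $\Gamma_n$ denote the terms of degree $n$. We have $b\le2$, $d^\eps=e^{-M}+o(1)$ and $d^\eta=o(1)$. It follows at once that $\|\Psi_1-\Gamma_1\|=o(1)$. From now on $n\ge3$. Constants raised to the power $n$ do not depend on $M_0$, provided that $\eps$ is small in terms of $M_0$.

Let $\pi$ be the probability measure proportional to $\jb w^{-1/20}\rho(dw)$. Its normalizing constant is $1+o(1)$, and under $\pi$ the density of $\log|w|$ is at most $\eps$. Write $P=\pi^{\otimes(n-1)}$. Fix $x_1,\dots,x_n$ with sum $X$. Let $\A$ be the set of inner velocities for which all inner particles annihilate during $(1,\tau]$. Then $\chi_{1,\tau}\le\indic_\A$, whatever the boundary lines.

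\medskip\noindent\emph{Step 1: large velocities.} On $\A$, the outermost annihilating pairs split $\{1,\dots,n-1\}$ into intervals of at least two indices. Consider such an interval $\{i,\dots,j\}$. We have $w_i>w_j$, and the positions $y_l+w_l$ at time $1$ increase with $l$. Therefore
\[\sum_{i<l\le j}|w_l-w_{l-1}|\le(y_j-y_i)+(y_j+w_j-y_i-w_i)\le2(y_j-y_i).\]
Put $\kappa_1=\kappa(1-e^{-M_0/2})/4$. We obtain
\begin{equation}\label{eq:cover}
\indic_\A\le e^{2\kappa_1X}\sum\prod e^{-\kappa_1|w_l-w_{l-1}|}.
\end{equation}
Here the sum is over the at most $2^n$ such partitions, and the product is over consecutive indices lying in the same interval.

Up to normalization, $\jb w^{2\eta}\rho(dw)=\jb w^{1/4}\pi(dw)$ and $\jb w^{1/2}\pi(dw)=\varrho(dw)$. Integrating along each interval with \eqref{eq:varrho}, we see that each product in \eqref{eq:cover}, multiplied by $\prod\jb{w_i}^{1/4}$, has norm at most $C^n$ in $L^2(P)$. By the Cauchy--Schwarz inequality, for any set $A$,
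\begin{equation}\label{eq:CS}
\int_{\A\cap A}\prod_{i=1}^{n-1}\jb{w_i}^{2\eta}\rho(dw_i)\le C^ne^{2\kappa_1X}P(\A)^{1/4}P(A)^{1/4}.
\end{equation}

\medskip\noindent\emph{Step 2: large $n$.} Let $k=\#\{i:x_i\le4\eps\}$. Two particles of speed at most $\eps d$ that collide by time $\tau$ start within distance $2\eps d\tau\le4\eps$. So at most $k$ pairs are of this kind, and on $\A$ at least $(n-1)/2-k$ particles have speed greater than $\eps d$. Now $\pi(|w|>\eps d)=1-e^{-M}+o(1)\le2M$. Markov's inequality, applied to $M^{-1}$ raised to the number of these particles, gives
\begin{equation}\label{eq:count}
P(\A)\le3^nM^{(n-1)/2-k}.
\end{equation}
Next, we have
\begin{equation}\label{eq:conv}
\int_{x_1+\dots+x_n=X}(1+x_1^{-1/4})M^{-k/4}\prod_{i=1}^nh(x_i)\le C_MC^n(1+X^{-1/4})e^{-\kappa X}.
\end{equation}
To see this, factor out $e^{-\kappa X}$. Bound pointwise the factor of the largest $x_i$, which is at least $X/n$, and integrate the other factors over $(0,X)$. For small $\eps$ each of these integrals is at most $C$. If $X\le1$, use for two of them, including that of $x_1$ when it is not the largest, the bound $C_MX^{1/3}$ (or $C_MX^{1/12}$ for $x_1$). The resulting power of $X$ is $-1/4$.

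Let $h_1(x)=(1+x^{-1/4})e^{-\kappa_2x}$, with $\kappa_2=\kappa(1+e^{M_0/2})/2$. Then $\kappa<\kappa_2\le(\kappa-2\kappa_1)b$. In particular $h_1/h$ is bounded, and tends to $0$ at $0$ and at $\infty$. Combine \eqref{eq:CS}--\eqref{eq:conv} at $X=bx$, and recall that $c_n\le(2M)^{(n-1)/2}$. If $M_0$ is small in terms of $K$, we get
\begin{equation}\label{eq:dom}
|\Psi_n(v,u;x)|+|\Gamma_n(x)|\le C_M2^{-n}\jb{dv}^\eta\jb{du}^\eta h_1(x).
\end{equation}

\medskip\noindent\emph{Step 3: moving a boundary line.} Let $A$ be the set on which $\chi_{1,\tau}$ changes when $w_0=0$ is replaced by $w_0=dv$. We claim that
\[P(A)\le Cn^2|v|/x_1.\]
Trajectories are segments starting to the right of both lines. So on $A$, two particles $i<j$ collide between the two lines, at a position $z$ with $|z|\le d|v|\tau=b|v|$. We may assume that $b|v|\le x_1/2$. Then $z<y_i$, both particles move to the left, and $|w_i|/|w_j|=(y_i-z)/(y_j-z)$. This confines $\log|w_i|-\log|w_j|$ to a fixed interval of length at most $4b|v|/x_1$. A union bound over $(i,j)$ proves the claim.

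We use this in \eqref{eq:CS}, and use the norm of $W$ for the change in the factor $W(w_0,w_1;x_1)$. As for \eqref{eq:dom}, we obtain
\begin{equation}\label{eq:holder}
|\Psi_n(v,u;x)-\Psi_n(0,u;x)|\le C_M2^{-n}\bigl(|dv|^\eta+\min(1,|v|^{1/4})\bigr)\jb{du}^\eta h_1(x).
\end{equation}
The symmetric bound holds in $u$. By \eqref{eq:dom} and \eqref{eq:holder}, both series converge in norm, uniformly on the ball. This gives analyticity and boundedness. It remains to show that $\|\Psi_n-\Gamma_n\|=o(1)$ for each fixed $n$.

\medskip\noindent\emph{Step 4: the limit.} Fix a large $H$. The ratio $h_1/h$ is small outside $[1/H,H]$. Also, since $\eta<1/4$, the right side of \eqref{eq:holder} divided by $|v|^\eta\jb u^\eta h(x)$ is small, for large $H$ and small $\eps$, unless $1/H\le|v|\le H$ and $|u|\le H$. It thus suffices to prove that
\begin{equation}\label{eq:local}
\Psi_n(v,u;x)-\Gamma_n(x)=o(1)\qquad\text{uniformly for }|v|,|u|\le H,\ x\in[1/H,H].
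\end{equation}
By the argument for \eqref{eq:conv}, the part of either integral where some $x_i$ is less than $1/H'$ is uniformly small when $H'$ is large. So we may assume that all $x_i\ge1/H'$.

Call the inner velocities \emph{separated} if all $|w_i|\le\eps$ and no ratio of two of the numbers $|w_1|,\dots,|w_{n-1}|,d$ lies in $[\eps,1/\eps]$. The complement has probability $O(n^2\eps\log(1/\eps))$, both under $P$ and under $\rho$ restricted to $[-1,1]$. By \eqref{eq:CS}, it contributes $o(1)$.

For separated velocities, $W(w_{i-1},w_i;x_i)=\gamma(x_i)+o(1)$ for all $i$, and no collision occurs before time $1$. The particles with $|w_i|<d$ move by $o(1)$ up to time $\tau$. A particle of speed $s>d$ has time to cross the whole interval by time $(X+1)/s$, which is less than $\tau$. Until then, all slower particles and both boundary lines move by $o(1)$. Hence $\chi_{1,\tau}=1$ exactly when the sequential rule with $q=d^\eps$ succeeds. Lemma~\ref{lem:seq} now gives \eqref{eq:local}.

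\medskip\noindent\emph{The step from time $0$.} The kernel $S_{\tau,b}$ is given by the formula in \eqref{eq:Psi}, with $\Phi_{0,\tau}W_0$ in place of $\Phi_{1,\tau}W$. The absence of collisions before time $1$ was needed only for \eqref{eq:cover}. For $W_0$ the inner speeds are at most $1$, so \eqref{eq:cover} holds with an extra factor $2^n$, and the same proof applies.
\end{proof}

\section{The limiting map}\label{sec:limit}

For large $M$, we understand $\Psi_{M,b}$ and $\Gamma_{M,b}$ as compositions of $j$ equal steps with parameters $M/j\in[M_0/2,M_0]$ and $b^{1/j}$. Identity \eqref{eq:Psi} remains true. For $b\in[0.9N,1.1N]$, the intermediate images of $g$ are densities $g_s$ with $s\in[0.9,1.12]$, and these are bounded in norm. Proposition~\ref{prop:step} and Cauchy's estimate therefore give the following.

\begin{corollary*}\end{corollary*}
\vspace{-\baselineskip}
\begin{lemma}\label{lem:large}
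For every $M_1\ge1$ there is $\zeta_0>0$ such that, on $\{\|W-g\|\le\zeta_0\}$ and uniformly in $M\in[1,M_1]$ and $b\in[0.9N,1.1N]$, the map $\Gamma_{M,b}$ has bounded first and second derivatives, while $W\mapsto\Psi_{M,b}W-\Gamma_{M,b}\gamma$ is $o(1)$ and has Lipschitz constant $o(1)$.
\end{lemma}

The next two lemmas describe the attraction of $g$, globally and locally.

\begin{lemma}\label{lem:attract}
If $\kappa$ is small enough, depending on $m$, then $\Gamma_{M,N}m$ is bounded in norm over $M\ge0$, and converges in norm to $g$ as $M\to\infty$.
\end{lemma}

\begin{proof}
We have $c_{2k+1}=N^{-1/2}4^{-k}\binom{2k}k(1-1/N)^k$. Hence $c_n\le C(Nn)^{-1/2}e^{-n/(2N)}$, and $Nc_n\to2g(x)$ when $n$ is odd and $n/N\to x$.

The function $\sum_{n\text{ odd}}m^{*n}(y)$ is bounded and tends to $1/2$. This is the key renewal theorem for the absolutely continuous law $m*m$, of mean $2$, applied to the bounded integrable function $m$, which vanishes at infinity \cite[Chapter VI.1]{As}.

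Let $\xi\in(0,1)$. For small $\lambda$ of either sign, $m^{*n}(y)\le Be^{-\lambda y}(\int e^{\lambda x}m)^{n-1}$. Therefore $\sum_{|n-y|>\xi y}m^{*n}(y)\le C_\xi e^{-c_\xi y}$ for some $c_\xi>0$.

Take $y=Nx$. Letting $\xi\to0$ after $N\to\infty$ shows that $\Gamma_{M,N}m\to g$ locally uniformly on $(0,\infty)$. Taking $\xi=1/2$ gives, for some $c,c'>0$,
\[\Gamma_{M,N}m(x)\le Cx^{-1/2}e^{-x/4}+CN^{1/2}e^{-cNx}\le Cx^{-1/2}e^{-c'x}.\]
Any $\kappa<c'$ is suitable.
\end{proof}

\begin{lemma}\label{lem:contract}
Let $N\ge1/\kappa$ and $b\in[0.9N,1.1N]$. If $\Delta$ is a function of $x$ with $\int\Delta=\int x\Delta=0$, then $\|D\Gamma_{M,b}(g)\Delta\|\le CN^{-1/6}\|\Delta\|$, where $C$ depends only on $\kappa$.
\end{lemma}

\begin{proof}
With $q=1-1/N$, we have
\[G_M'\bigl((1+2\lambda)^{-1/2}\bigr)=N^{-1/2}\Bigl(1-\frac q{1+2\lambda}\Bigr)^{-3/2}.\]
Expand in powers of $q$, invert the Laplace transform, and apply Kummer's transformation. This gives
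\[D\Gamma_{M,b}(g)\Delta(x)=bN^{-1/2}(\Delta+\Delta*F)(bx),\qquad F(x)=\tfrac{3q}4e^{-x/(2N)}\,{}_1F_1\bigl(-\tfrac12;2;-\tfrac{qx}2\bigr).\]
The $i$th derivative of $y\mapsto{}_1F_1(-\frac12;2;-y)$ is a multiple of ${}_1F_1(i-\frac12;i+2;-y)$, which is $O((1+y)^{1/2-i})$. Thus $|F^{(i)}(x)|\le C(1+x)^{1/2-i}e^{-x/(3N)}$ for $i\le2$.

Assume $\|\Delta\|=1$. The two vanishing moments give
\[\Delta*F(x)=\int_0^\infty\Delta(y)\bigl[\indic_{\{y<x\}}F(x-y)-F(x)+yF'(x)\bigr]dy.\]
By Taylor's formula, the range $y\le x/2$ contributes at most $C(1+x)^{-3/2}e^{-x/(6N)}$. The range $y>x/2$ contributes at most $C(1+x)^{3/2}e^{-\kappa x/2}$. Hence $|\Delta+\Delta*F|(x)\le Cx^{-2/3}e^{-x/(6N)}$. After rescaling, the bound becomes $CN^{-1/6}x^{-2/3}e^{-0.15x}\le CN^{-1/6}h(x)$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}: Dynamic scaling}\label{sec:main}

We fix $N=e^{2M}$ large, then $\zeta>0$ small compared with the $\zeta_0$ given by Lemma~\ref{lem:large} for $M_1=2M$, and finally take $\eps$ small. Constants $C$ below do not depend on $N$. We keep $\tau=e^{M/\eps}$.

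Let $\gamma,\gamma'$ be at distance $O(\zeta)$ from $g$, and let $\Delta=\gamma'-\gamma$. Subtracting from $\Delta$ a combination of two fixed functions to cancel its first two moments, we deduce from Lemmas~\ref{lem:large} and~\ref{lem:contract} that
\begin{equation}\label{eq:lip}
\|\Gamma_{M,b}\gamma'-\Gamma_{M,b}\gamma\|\le(CN^{-1/6}+C_N\zeta)\|\Delta\|+C_N\Bigl(\Bigl|\int\Delta\Bigr|+\Bigl|\int x\Delta\Bigr|\Bigr).
\end{equation}
Differentiating the Laplace transform at $0$ also gives
\begin{equation}\label{eq:mean}
\int x\,\Gamma_{M,b}\gamma=\frac1b\,G_M'\Bigl(\int\gamma\Bigr)\int x\gamma,\qquad G_M'(1)=N.
\end{equation}

\subsection{A priori estimates}

\begin{lemma}\label{lem:trap}
There is $r_0>0$, independent of $\eps$, and for small $\eps$ there is $t_0$, such that for all $t\ge t_0$ and $|r-1|\le r_0$,
\[\|S_{t,r/c(t)}-g\|\le\zeta\qquad\text{and}\qquad c(t)/c(\tau t)=N(1+o(1)).\]
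\end{lemma}

\begin{proof}
Suppose that $W=S_{t,\ell}$ satisfies $\|W-g\|\le\zeta$ for some $\ell$. Let $s=\int x\gamma$, so that $|s-1|\le C\zeta$ and $\|\gamma-g_s\|\le C\zeta$. By Proposition~\ref{prop:chain}, $\int\gamma=1+o(1)$ and $1/(\ell c(t))=s+o(1)$. Apply \eqref{eq:lip} to $\gamma$ and $g_s$. By Lemma~\ref{lem:large}, for all $b\in[0.9N,1.1N]$,
\[\|S_{\tau t,b\ell}-g_{sN/b}\|\le\zeta/2.\]
Taking $b=N$ in \eqref{eq:mean} and using Proposition~\ref{prop:chain} again, we get $1/(N\ell c(\tau t))=s+o(1)$. This gives the asserted ratio of densities.

The unit $b\ell=r/c(\tau t)$ corresponds to $sN/b=1/r+o(1)$. Since $\|g_{s'}-g\|\le C|s'-1|$ near $s'=1$, we conclude that $\|S_{\tau t,r/c(\tau t)}-g\|\le\zeta$ whenever $|r-1|\le r_0$, where $r_0$ is a small multiple of $\zeta$.

It remains to start this induction on a whole interval $[t_1,\tau t_1]$. By Lemma~\ref{lem:attract}, there is $M_2\ge1$ such that $\Gamma_{M',e^{2M'}}m$ is within $\zeta/2$ of $g$ for all $M'\ge M_2$. The whole orbit is bounded, so a bounded number of applications of Proposition~\ref{prop:step} gives
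\[\|S_{e^{M'/\eps},\,e^{2M'}}-g\|\le\zeta/2+o(1)\qquad\text{for }M'\in[M_2,M_2+M].\]
We may take $t_0=e^{(M_2+M)/\eps}$.
\end{proof}

\subsection{Loss of memory}

\begin{proposition}\label{prop:memory}
Consider two systems, possibly identical, with the same $\eps$, and suppose that Lemma~\ref{lem:trap} holds for both. Mark the second with primes. If $t,t'\ge t_0\tau^k$, then $\|S(t)-S'(t')\|\le2\zeta\,2^{-k}$.
\end{proposition}

\begin{proof}
For $0\le j\le k$, let $t_j=t\tau^{j-k}$ and $t'_j=t'\tau^{j-k}$. Choose the units $\ell_j=1/c(t_j)$ and $\ell'_j=\ell_j\,c(t)/c'(t')$. Then the kernels $W_j=S_{t_j,\ell_j}$ and $W'_j=S'_{t'_j,\ell'_j}$ evolve by the \emph{same} maps $\Psi_{M,b_j}$, where $b_j=\ell_{j+1}/\ell_j=N(1+o(1))$. Put
\[D_j=\|W'_j-W_j\|,\qquad\mu_j=\frac1{\ell'_jc'(t'_j)}-1.\]
By construction $\mu_k=0$ and $D_k=\|S(t)-S'(t')\|$.

Suppose that $|\mu_j|\le r_0/2$. By Lemma~\ref{lem:trap}, both kernels at step $j$ are within $\zeta$ of $g$. By Proposition~\ref{prop:chain}, $Z(W'_j)=Z(W_j)=1$ and $\Lambda(W'_j)-\Lambda(W_j)=\mu_j$. So $\Delta=\gamma'_j-\gamma_j$ satisfies
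\[\Bigl|\int\Delta\Bigr|+\Bigl|\int x\Delta-\mu_j\Bigr|\le o(1)D_j.\]
Then \eqref{eq:lip}, \eqref{eq:mean} and Lemma~\ref{lem:large} give, for some $\xi=o(1)$,
\begin{equation}\label{eq:cone}
D_{j+1}\le\tfrac14D_j+C_N|\mu_j|,\qquad|\mu_{j+1}-\mu_j|\le\xi D_j.
\end{equation}

We prove by \emph{backward} induction that $D_j\le2\zeta$ and $|\mu_j|\le2\xi D_j$. This holds for $j=k$. Assume it for $j+1$. Lemma~\ref{lem:trap} gives $1+\mu_j=(1+\mu_{j+1})(1+o(1))$, so $|\mu_j|\le r_0/2$. Hence $D_j\le2\zeta$ and \eqref{eq:cone} applies. It yields
\[|\mu_j|\le\xi D_j+2\xi\bigl(\tfrac14D_j+C_N|\mu_j|\bigr).\]
Once $8\xi C_N\le1$, this implies $|\mu_j|\le2\xi D_j$, as required.

Substituting in \eqref{eq:cone} gives $D_{j+1}\le D_j/2$ for all $j<k$.
\end{proof}

\subsection{Conclusion}

Let $\sigma=\log2/\log\tau$. Comparing a system with itself shows that $S(t)$ is Cauchy, and that $\|S(t)-S_\infty\|=O(t^{-\sigma})$ for some kernel $S_\infty$. Comparing it with the reference model shows that $S_\infty$ depends only on $\eps$. Formula \eqref{eq:palm} with $W=S_\infty$ defines a stationary Markov chain, and Proposition~\ref{prop:chain} gives the convergence of laws and moments in b).

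For $M'\in[M,2M]$, Proposition~\ref{prop:chain} gives
\[c(t)/c(e^{M'/\eps}t)=e^{2M'}\Lambda\bigl(\Psi_{M',e^{2M'}}S(t)\bigr).\]
The right side is a Lipschitz function of $S(t)$, and is bounded away from $0$. So $f(y)=\log c(e^y)$ satisfies
\[f(y+z)-f(y)=\varphi(z)+O(e^{-\sigma y})\]
uniformly in $z\in[\log\tau,2\log\tau]$, for a function $\varphi$ depending only on $\eps$. By taking differences, this extends to $z\in[0,\log\tau]$, and then to every $z\ge0$.

The function $\varphi$ is additive and monotone, so $\varphi(z)=-\alpha z$. Summing the errors shows that $f(y)+\alpha y$ converges with error $O(e^{-\sigma y})$. This is a). The velocity unit $1/(tc(t))$ is then asymptotic to a constant times $t^{-\beta}$, and $V_0\ne0$ almost surely. This completes b).

Lemma~\ref{lem:trap} gives $\tau^\alpha=N(1+o(1))$, that is, $\alpha/\eps=2+o(1)$. Finally, $\zeta$ can be chosen arbitrarily small, so $\|S_\infty-g\|=o(1)$. Since $\mathsf L$ and $\mathsf R$ equal $J+o(1)$ in $L^2(\rho)$, formula \eqref{eq:palm} shows that the velocities tend to $0$ in probability and that the law of $Y_0$ tends to $g$. \qed

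\section{Proof of Theorem~\ref{thm:bullet}: The bullet problem}\label{sec:bullet}

Now $\eps$ is fixed. Let $\delta(t)=1/(tc(t))$. This function is continuous, and asymptotic to a constant times $t^{-\beta}$. Note that $\nu=\eps/2+o(\eps)\in(0,1/2)$.

Take $W=S(t)$ in the proof of Proposition~\ref{prop:chain}. Equation \eqref{eq:eigen} holds at every point, so
\[\frac{R_t(\delta(t)v)}{R_t(0)}=e^{-\kappa_0v}\frac{(T\mathsf R)(v)}{(T\mathsf R)(0)},\]
and the denominator on the right is close to $1$. For each $v$, this ratio converges to a limit $r(v)$ as $t\to\infty$. As $R_t$ is nonincreasing, $r(v)\ge1$ for $v\le0$. In the same way,
\[c(t)=\delta(t)^\eps a(0)L_t(0)R_t(0)\,\frac{(\mathsf L,\mathsf R)}{(T^\top\mathsf L)(0)\,(T\mathsf R)(0)},\]
where the fraction has a positive limit. By symmetry $L_t(0)=R_t(0)$. Hence, for some $C_0>0$,
\begin{equation}\label{eq:R0}
R_t(0)\sim C_0\,\delta(t)^\nu.
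\end{equation}
In particular $\theta(v)=0$ for $v\ge0$.

For large $s$ and $w\le-\delta(s)$, we have $R_s(w)\le C|w|^\nu$. This is trivial unless $|w|$ is small. When $|w|$ is small, it follows from \eqref{eq:R0} by bounding $R_s(w)$ by $R_{s'}(w)$, at a time $s'\le s$ with $\delta(s')=|w|$.

Let $v<0$. Decompose according to the first particle that touches the line of velocity $v$, and the time $s$ at which it does so. Writing $V=v/\delta(s)$, we get
\[R_t(v)-\theta(v)=\int_t^\infty\frac{ds}s\int_{U<V}(V-U)\,S(s)(V,U;V-U)\,R_s(\delta(s)U)\,\rho(dU).\]
The kernels $S(s)$ are bounded in norm. So, when $|V|\ge1$, the inner integral is at most
\[C|v|^\nu|V|^{2\eta+\eps-1}\le C|v|^\nu|V|^{-1/2}.\]

Fix $H\ge1$, and let $t$ be the last time at which $\delta(t)=|v|/H$. For $s\ge t$ and small $|v|$, we have $|V|\ge\max(1,\frac12H(s/t)^\beta)$. Therefore
\[0\le R_t(v)-\theta(v)\le C|v|^\nu H^{-1/2},\]
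with $C$ independent of $H$. On the other hand, as $v\uparrow0$, \eqref{eq:R0} gives
\[|v|^{-\nu}R_t(v)\to C_0H^{-\nu}r(-H)\ge C_0H^{-\nu}.\]
So the upper and lower limits of $|v|^{-\nu}\theta(v)$ are finite and differ by at most $CH^{-1/2}$. The lower limit is at least $C_0H^{-\nu}-CH^{-1/2}$, which is positive for large $H$ because $\nu<1/2$. Letting $H\to\infty$ shows that the limit exists and is positive. By monotonicity, $\theta(v)>0$ for every $v<0$. \qed

\end{document}
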